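\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\rmL}{\mathrm{L}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\LapFol}{\Delta^{\mathrm{fol}}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
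\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Spectral gap and Hurwitz spaces for strata]
{Spectral gap and Hurwitz spaces for strata: The case of simple zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The action of $\SL(\RR)$ on a stratum of abelian differentials has a spectral gap. It governs the mixing rate of the Teichm\"uller flow and the error terms obtained from Siegel--Veech transforms. The known proofs give no useful information on how this gap depends on the genus.

We show that on the principal stratum in genus~$g$ the foliated Laplacian has no spectrum in $(0,g^{-C})$, for an absolute constant~$C$. The proof passes through simply branched covers of a torus. Using the Hodge index theorem we show that the braid group acts on the covers of prime degree~$d$ with $n\ge40$ branch points with spectral gap at least $(nd)^{-C}$.
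\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Laplacian of the modular surface has no spectrum in $(0,1/4)$, and by Selberg~\cite{Sel65} that of a congruence cover has none in $(0,3/16)$. Such a bound is useful because it holds along a whole family of spaces of growing size. The modular surface also begins a second family, the strata of area one translation surfaces, in which the genus takes the place of the level. The group $\SL(\RR)$ acts on each component of a stratum and preserves the Masur--Veech measure. On rotation invariant functions its Casimir element induces the foliated Laplacian~$-\LapFol$.

Athreya, Lagac\'e, M\"oller and Raum~\cite{ALMR24} obtained the spectral decomposition for the stratum $\cH(0,0)$ of marked tori, found no complementary series there, and asked what happens for general strata. From genus two on the strata are not homogeneous, and much less is known. Avila, Gou\"ezel and Yoccoz~\cite{AGY06} proved that there is a spectral gap, and Avila and Gou\"ezel~\cite{AG13} proved that the spectrum below $1/4$ is discrete. The size of the gap is the subject of a question of Yoccoz, see~\cite{Mag19}, but neither proof provides an explicit bound for it, as noted in \cite[Section~3.1]{NRW20}. Two questions arise.
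\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} The number of combinatorial types of surfaces in a stratum grows faster than exponentially in the genus. Can a bottleneck among them make the gap exponentially small?
\item\label{Q2} The stratum $\cH(0,0)$ is tractable because of its translations of relative periods. Do these give spectral information in higher genus?
\end{enumerate}
In this paper we answer both for the principal stratum $\cH=\cH(1^{2g-2})$, which is open and dense among all area one differentials of genus~$g$. We write $\mu$ for its Masur--Veech probability measure.

\medskip
\paragraph{\textbf{The perspective of Hurwitz spaces}}
For a cover of a torus, translating relative periods means moving the branch points. This gives an action of the braid group of the torus on a finite set of covers. Its standard generators are recalled in Section~\ref{ssec:moves}.

\begin{theorem}\label{thm:hurwitz}
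Let $d\ge3$ be prime and $n\ge40$ be even. Let $\Omega$ be the set of isomorphism classes of connected covers of the torus of degree~$d$, simply branched over $n$ given points. Every $F\colon\Omega\to\RR$ of mean zero satisfies
\[
\sum_{\omega\in\Omega}F(\omega)^2\le (nd)^C\sum_{s}\sum_{\omega\in\Omega}\big(F(s\omega)-F(\omega)\big)^2,
\]
where $s$ runs over the standard generators and $C$ is an absolute constant.
\end{theorem}

The set $\Omega$ has size exponential in~$n$, so that transitivity alone gives an exponentially large constant.

\medskip
\paragraph{\textbf{The perspective of intersection theory}}
Moving three consecutive branch points produces a finite cover of $\overline{M}_{0,5}$. The Hodge index theorem on this surface yields a Bochner inequality. It implies that an eigenfunction with very small eigenvalue has a nearly parallel gradient. The inequality leaves no margin, so such gradients must be excluded separately. An identity modelled on the lantern relation shows that the gradient remains visible on covers in which pairs of branch points have collided to form nodes. Nodes can be carried freely around the cover, and this forces the gradient to vanish.

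\medskip
\paragraph{\textbf{The perspective of dynamics}}
When $d$ is a large power of $n=2g-2$, the covers in $\Omega$ form a fine net in the stratum. Theorem~\ref{thm:hurwitz} then becomes a Poincar\'e inequality for~$\mu$, with motions in all stable and unstable directions. To reach $\LapFol$, which sees only the orbit directions, we add noise along stable leaves to the Teichm\"uller flow. The noise hardly affects correlations, while the Poincar\'e inequality shows that it dissipates $\rmL^2$-norm.

\medskip
\paragraph{\textbf{The main results}}
The answer to~\ref{Q1} is negative, and the proof answers~\ref{Q2} positively.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every $g\ge2$, the foliated Laplacian of $\cH(1^{2g-2})$ has no spectrum in $(0,g^{-C})$.
\end{theorem}

The gap controls matrix coefficients by Ratner~\cite{Rat87}, see \cite[Theorem~3.2]{NRW20}. Nevo, R\"uhr and Weiss \cite[Theorem~1.1]{NRW20} convert decay at rate $e^{-\alpha t}$ into an error term for counting saddle connections, whose exponent improves on~$2$ by at least a fixed multiple of~$\alpha$. We thus obtain the following, where $g_t=\operatorname{diag}(e^t,e^{-t})$.

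\begin{corollary}
There is an absolute constant $C$ with these properties for all $g\ge2$. If $f_1,f_2\in\rmL^2(\cH)$ have mean zero and one square-integrable derivative along rotations, then $\langle f_1\circ g_t,f_2\rangle=O_{f_1,f_2}(e^{-|t|/g^C})$. For $\mu$-almost every~$X$, the number of saddle connections of length at most $R$ is
\[
c_{\mathrm{SV}}\,\pi R^2+O_X\big(R^{\,2-g^{-C}}\big),
\]
where $c_{\mathrm{SV}}$ is the Siegel--Veech constant of~$\cH$.
\end{corollary}

The exponent $C$ is large and we do not compute it. We do not decide whether the gap of the principal stratum is bounded below independently of~$g$, and we do not treat the other strata.

\medskip
\paragraph{\textbf{Notes and references}}
The closest earlier results are \cite{AGY06,AG13}, and the gaps uniform over congruence covers of a fixed stratum in \cite{Mag19,MR19}. Transitivity of the action in Theorem~\ref{thm:hurwitz} is a theorem of Gabai and Kazez~\cite{GK87}, which we use.

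Passing from angles between subspaces of invariants to a spectral gap is Garland's method~\cite{Gar73}, in the form of \cite{DJ02,Kas11}. The threshold $1/2$ for linear arrangements, and its connection with Hodge theory, appear in~\cite{LLO25}. Our arrangement is cyclic, and then $1/2$ is not sufficient. For qualitative uses of Hodge theory on quotients of curve complexes see~\cite{Put26}. The count ``three minus four'' in Lemma~\ref{la:curvature} imitates the proof by the lantern relation that mapping class groups are perfect~\cite{Har83}. The function used there is a sum of cylinder moduli, as in~\cite{EKZ14}, and the weights are those of tropical Hurwitz theory~\cite{CJM10}. Moving a pair of equal transpositions is a classical device, see~\cite{BE84}. Our plaques are a variant of Veech's zippered rectangles~\cite{Vee82}. Auxiliary noise was used to prove decay of correlations in~\cite{LSV99}.

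\medskip
\paragraph{\textbf{Organization of the paper}}
Section~\ref{sec:plaques} contains hyperbolicity estimates with polynomial dependence on the genus. Section~\ref{sec:hurwitz}, which can be read on its own, proves Theorem~\ref{thm:hurwitz}. We transfer the result to the stratum in Section~\ref{sec:transfer} and deduce Theorem~\ref{thm:main} in Section~\ref{sec:gap}.

Throughout, $n=2g-2$ and $D=4g-3$. The letter $C$ denotes an absolute constant that may change from line to line. Outside Section~\ref{sec:hurwitz}, $A\lesssim B$ means $A\le n^CB$, for numbers or for measures, and $n$ is assumed large. The finitely many remaining genera are covered by~\cite{AGY06}.

\section{Period coordinates and unstable plaques}\label{sec:plaques}

The goal of this section is to partition unstable leaves into convex plaques, and to show in Lemma~\ref{la:diam} that these shrink at a rate that is an inverse power of the genus.

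\subsection{The Finsler norm}
Let $X$ be a translation surface of any area with a set $\Sigma$ of $n$ simple zeros. Put $V=H^1(X,\Sigma;\RR)$, a space of dimension $D$ with integer lattice~$V_\ZZ$. We identify these spaces along paths by the flat connection. The periods of $X$ are $x+iy$ with $x,y\in V$, and we also write $X=(x,y)$. The intersection form gives $\area(X)=\langle x,y\rangle$. Along an \emph{unstable leaf} only $x$ varies, and along a \emph{stable leaf} only $y$ varies. We write $\sys(X)$ for the length of a shortest saddle connection.

For $v\in V\otimes\CC$ let $\|v\|_X=\sup_\gamma|v(\gamma)|/|\gamma|$, the supremum being over saddle connections. Along a path of length $L$ for this metric, the norm and the systole change by a factor at most~$e^L$, and the metric is complete, see \cite[Section~2.2.2]{AGY06} and \cite[Proposition~5.5]{AG13}. Hence, if $\|v\|_X\le1/4$, the straight segment from $X$ to $X+v$ exists, and along it norms change by a factor $1+O(\|v\|_X)$. In particular, balls of equal radius for the norms at two points at distance $O(1/D)$ have comparable volumes.

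By Chew's theorem, in the form of \cite[Lemma~2.3]{ACM19}, $X$ has a Delaunay triangulation in which every saddle connection $\gamma$ is homotopic to an edge path of length at most $\sqrt{10}\,|\gamma|$.

\begin{lemma}\label{la:basis}
The lattice $V_\ZZ$ has a basis of vectors of norm at most $\sqrt{10}/\sys(X)$ with intersection numbers in $\{0,\pm1\}$. If the saddle connections shorter than $s$ span a subspace of $H_1(X,\Sigma;\RR)$ of dimension at most one, all but one of these vectors have norm at most $\sqrt{10}/s$.
\end{lemma}

\begin{proof}
In the dual graph of the triangulation choose a spanning tree of maximal total length, where a dual edge is given the length of the edge it crosses. The edges $e$ not crossed by the tree form a basis of $H_1(X,\Sigma;\ZZ)$. The dual basis consists of the fundamental cycles~$c_e$. The cycle $c_e$ crosses each edge at most once and crosses none shorter than~$e$, so $\|c_e\|_X\le\sqrt{10}/|e|$. Once the tree is contracted, two such cycles meet in a single point.
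\end{proof}

Call $X$ \emph{$\delta$-thick} if $\sys(X)\ge\delta$ and $\area(X)\le1/\delta$. In this section $\Lambda$ denotes a bound of the form $(n/\delta)^C$. On a $\delta$-thick surface the diameter and the Delaunay edges have length at most~$\Lambda$. Expanding in the basis above gives
\begin{equation}\label{eq:thick}
|\langle a,c\rangle|\le\Lambda\|a\|_X\|c\|_X,\qquad \|c\|_X\le\Lambda\max_e|c(e)|.
\end{equation}
Moreover two straight segments of length at most $\Lambda$ cross at most $\Lambda^C$ times.

\subsection{Plaques}
Fix $\ell>0$ such that $2\ell$ is not a period of~$y$. Let $J_\ell$ be the union of the vertical segments of length $\ell$ starting at zeros. Suppose that $X$ has no vertical saddle connection of length at most $2\ell$ and that every horizontal leaf meets~$J_\ell$. Cut $X$ along $J_\ell$, and along the horizontal leaves through the zeros and through the tips of $J_\ell$ until they hit~$J_\ell$. This gives $O(n)$ rectangles, of widths $w_e$ and of heights at most~$\ell$.

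Regard the rectangles as the upward edges of a directed graph whose vertices are the maximal horizontal cuts. The widths form a circulation on this graph. Each $w_e$ is a period of~$x$, the decomposition persists under small changes of~$x$, and any positive circulation can serve as the widths of a surface with the same~$y$. Thus $x\mapsto(w_e)$ identifies $V$ with the space of circulations, and these surfaces form an open convex cone. We call it the \emph{plaque of $X$ at scale~$\ell$}. Plaques of one scale are disjoint and refine those of smaller scales. An unstable path that meets no surface with a vertical saddle connection of length at most $2\ell$ stays in one plaque. We use two more properties.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The directed cycles span~$V$. Such a cycle $c$ has $w_e(c)\in\{0,1\}$ and $0<\langle c,y\rangle\le Cn\ell$. Adding a positive multiple of $c$ maps the plaque into itself.
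\item\label{P2} If $\gamma$ is a saddle connection with $x(\gamma)>0$ and $|y(\gamma)|\le\ell$, then evaluation on $\gamma$ is a sum of the functionals $w_e$, possibly with repetitions.
\end{enumerate}
To see~\ref{P2}, sweep out the triangle between $\gamma$ and the vertical segment at its initial point by horizontal segments, until a zero is met. Continue from the vertical segment at this zero. In this way $\gamma$ is homotoped to a staircase whose vertical steps lie in $J_\ell$ and whose horizontal steps all point to the right.

For almost every $X\in\cH$, let $\cP_t(X)$ be the polytope of area one surfaces in the plaque at scale~$e^t$. These partitions define increasing $\sigma$-algebras $\cF_t$, with conditional expectations~$E_t$. The conditional measures of $\mu$ are uniform on the polytopes, and
\begin{equation}\label{eq:filtration}
E_t(u\circ g_{-T})=(E_{t+T}u)\circ g_{-T}.
\end{equation}

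\begin{lemma}\label{la:thin}
For $0<\delta\le1$ the widths at scale one satisfy $\PP(\min_e w_e<\delta\mid\cF_0)\le Cn^3\delta$. Consequently $\PP(\sys(g_tX)<\delta\mid\cF_s)\le Cn^3\delta$ for $s\le t$.
\end{lemma}

\begin{proof}
Give the cone the probability density proportional to $e^{-\area}$. The area is independent of the projective class and is at most $2D$ with probability at least~$1/2$. Let $c$ be a directed cycle through~$e$. The translates of $\{w_e<2D\delta\}$ by $2D\delta jc$, for integers $0\le j\le(nD\delta)^{-1}$, are disjoint and have comparable mass by~\ref{P1}. So this set has mass $O(n^2\delta)$, and we sum over~$e$. The second claim follows from~\ref{P2} and~\eqref{eq:filtration}.
\end{proof}

\subsection{Contraction}
Let $V_0(X)=\{c\in V:\langle c,x\rangle=\langle c,y\rangle=0\}$.

\begin{lemma}\label{la:contraction}
Let $0<\theta<1$, $N\ge2$ and $T\ge(n/\theta)^C\log N$. Conditionally on $\cF_0$, with probability at least $1-\theta$, all $c\in V_0(X)$ satisfy
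\[
Ne^{-T}\|c\|_X\le\|c\|_{g_TX}\le N^{-1}e^{T}\|c\|_X.
\]
\end{lemma}

\begin{proof}
Let $\alpha=a\de x+b\de y$ be the harmonic form representing the absolute class of~$c$, and let $|c|=\|\alpha\|_2$ be its Hodge norm. Forni's formula~\cite{For02} for the derivative along $g_t$ reads $\frac{\mathrm d}{\mathrm dt}|c|^2=2(\|b\|_2^2-\|a\|_2^2)$.

The form $h\de z$ with $h=a-ib$ is holomorphic, and $h$ has mean zero because $c\in V_0$. Suppose that $X$ is $\delta$-thick. The complement of the $\delta/8$-neighborhood of $\Sigma$ is connected and has diameter at most~$\Lambda$. On it $|h'|=|\nabla a|\le\Lambda\|a\|_2$, so that $h$ is within $\Lambda\|a\|_2$ of a constant~$h_0$. The norm of the holomorphic form $(h-h_0)\de z$ on the removed discs is bounded by a multiple of its norm on the surrounding annuli. Hence $\|h\|_2\le\|h-h_0\|_2\le\Lambda\|a\|_2$, and likewise for~$b$. Thus $|\frac{\mathrm d}{\mathrm dt}\log|c||$ is at most $1$ always, and at most $1-1/\Lambda$ at $\delta$-thick times.

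For the relative part let $r(c)=\max_\gamma|c(\gamma)-\int_\gamma\alpha|$, over paths $\gamma$ between zeros. The difference depends only on the endpoints. On a thick surface the integral of $\alpha$ along a Delaunay edge is at most $\Lambda|c|$. So the relative class of $\alpha$ has norm at most $\Lambda|c|$, and $|c|^2=|\langle c,*\alpha\rangle|\le\Lambda\|c\|_X|c|$ by~\eqref{eq:thick}. Hence $\|c\|_X$ and $|c|+r(c)$ agree up to a factor~$\Lambda$. Also $r(c)$ changes by at most $\Lambda|c|$ in unit time.

By Lemma~\ref{la:thin}, with probability at least $1-\theta$ the surface $g_tX$ is $\theta/(Cn^3)$-thick for half of the times in $[0,T]$, and $\theta/(Cn^3T)$-thick for all of them. Summing the changes of $r(c)$ shows that, in either time direction, the norm then grows by a factor at most $(nT/\theta)^C\exp(T-(\theta/n)^CT)$.
\end{proof}

Let $\cD_t=\cP_t(X)-\cP_t(X)\subset V$, and put $\diam_t(X)=\sup_{c\in\cD_t}\|c\|_X$.

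\begin{lemma}\label{la:diam}
There is $\kappa\in[n^{-C},1]$ such that for all $0<\delta\le1$ and $0\le s\le t$,
\[
\PP\big(\sys(X)\ge\delta,\ \diam_t(X)>\Lambda e^{-\kappa(t-s)}\bigm|\cF_s\big)\le\Lambda e^{-\kappa(t-s)},\qquad\Lambda=(n/\delta)^C.
\]
\end{lemma}

\begin{proof}
A convex body $\cP$ of dimension $D-1$ with centroid $0$ satisfies $\cP-\cP\subset D\cP$. A uniform point lies in $(1-\eta/D)\cP$ with probability at least $1-\eta$. So with this probability, conditionally on $\cF_t$, all $c\in\cD_t$ satisfy $|w_e(c)|\le D^2w_e/\eta$ at scale~$e^t$. By~\ref{P2} we then have
\begin{equation}\label{eq:deep}
|c(\gamma)|\le D^2\eta^{-1}|x(\gamma)|\qquad\text{for } c\in\cD_t \text{ and } |y(\gamma)|\le e^t.
\end{equation}

Let $N$ be a large power of~$n$. Take $T\lesssim1$ from Lemma~\ref{la:contraction} with $\theta=1/10$, and put $T'=T+C\log n$. Conditionally on $\cF_0$, the following all hold with probability at least~$1/2$: the conclusion of that lemma; the bound~\eqref{eq:deep} for $t=T'$ and $\eta=1/10$; the widths at scale one and $\sys(g_TX)$ are at least~$n^{-4}$. Applying~\eqref{eq:deep} to the Delaunay edges of $g_TX$ gives $\|c\|_{g_TX}\lesssim e^{-T}$ for $c\in\cD_{T'}$. Write $c=c_0+\lambda y$ with $c_0\in V_0$. By~\eqref{eq:thick}, $|\lambda|\lesssim e^{-2T}$ and $\|c_0\|_{g_TX}\lesssim e^{-T}$. Hence $\|c\|_X\lesssim1/N$. At scale one $|w_e(c)|\le(2+w_e)\|c\|_X<w_e$, so $X\pm c\in\cP_0(X)$.

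We have shown $\PP(\cD_{T'}\subset\frac12\cD_0\mid\cF_0)\ge1/2$. The sets $\cD_t$ decrease. By~\eqref{eq:filtration} and Chernoff's bound, $\cD_{r+jT'}\subset2^{-j/4}\cD_r$ outside an event of $\cF_r$-conditional probability $e^{-j/8}$. Take $r=s+\log\Lambda$. For $\delta$-thick $X$, \eqref{eq:thick} and~\eqref{eq:deep} give $\diam_r(X)\le\Lambda/\eta$ outside an event of conditional probability~$\eta$. The lemma follows with $\kappa=1/(20T')$ and $\eta=e^{-\kappa(t-s)}$.
\end{proof}

\section{Hurwitz spaces and their spectral gap}\label{sec:hurwitz}

In this section we prove Theorem~\ref{thm:hurwitz}. A small eigenvalue gives a nearly parallel gradient by Lemma~\ref{la:bochner}. We follow this gradient to covers with ten nodes in Lemmas~\ref{la:fusion} and~\ref{la:descent}, and show in Lemma~\ref{la:vanishing} that it nearly vanishes there. Here $A\lesssim B$ means $A\le(nd)^CB$, and all norms are $\ell^2$-norms for counting measure.

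\subsection{Configurations and moves}\label{ssec:moves}
Place the branch points on a vertical circle of the torus, and let $\sigma_i\in S_d$ be the horizontal monodromy just above the $i$-th one. A cover is a conjugacy class of transitive tuples
\[
(\sigma_0;\tau_1,\dots,\tau_n;b),\qquad \sigma_i=\sigma_{i-1}\tau_i,\qquad\sigma_n=b\sigma_0b^{-1},
\]
with transpositions $\tau_i$, which we call \emph{letters}. Since $d$ is prime, the monodromy group is~$S_d$. The cycles of the $\sigma_i$ are the core curves of the horizontal cylinders.

A \emph{node} is a pair $\tau\tau$ of equal consecutive letters, treated as a single point of the torus with trivial monodromy. A \emph{particle} is a letter or a node. For $0\le r\le10$ let $\Omega_r$ be the set of configurations with $r$ numbered nodes and $n-2r$ letters that remain transitive when the nodes are deleted. So $\Omega_0=\Omega$. Cylinders always refer to the cover with the nodes deleted.

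The braid group of $k=n-r$ points of the torus acts on~$\Omega_r$. Its \emph{standard generators}, with indices modulo~$k$, are the following.
\begin{itemize}
\item The \emph{twist} $H_i$ moves particle $i$ once around its horizontal circle. For a node it only conjugates the transposition by~$\sigma_i$.
\item The half turn $B_i$ exchanges particles $i$ and $i+1$, conjugating one of them by the monodromy of the other.
\item The shift $R$ moves every particle to the next position. The power $R^k$ acts trivially.
\end{itemize}
The Hurwitz space of primitive simply branched covers of a torus of given degree and genus is connected (\cite{GK87}, see \cite[Theorem~1.3]{Buj14}). Hence the action on $\Omega$ is transitive.

Let $G_j=\langle H_j,H_{j+1},B_j\rangle$, the braid group of the horizontal annulus containing particles $j$ and $j+1$. It changes only two transpositions and the gluing along at most four circles, so its orbits have size at most~$d^C$. Let $P_j$ be the average over $G_j$-orbits, acting on functions invariant under all twists. The projections $P_i$ and $P_j$ commute unless $i-j=\pm1$.

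We say that particles $j$ and $j+1$ are \emph{apart} if no cycle of $\sigma_j$ meets the supports of both. If they are apart, or are both nodes, then $B_j^2$ acts trivially on the $G_j$-orbit. That orbit then consists of an orbit of $\langle H_j,H_{j+1}\rangle$ and its image under~$B_j$.

\subsection{The Hodge index theorem}
Consider the braid group of three points of an annulus, generated by $H_1,H_2,H_3,B_1,B_2$. Let $G'$ be the subgroup of pure braids in which the first two points stay together as a cluster. Let $B'$ be a half turn that takes the third point below this cluster.

\begin{lemma}\label{la:hodge}
Let this braid group act on a finite set. Let $u,u'$ be real twist invariant functions of mean zero on each orbit, with $u$ invariant under $B_2$ and $u'$ invariant under~$B_1$. Then
\[
q:=\|u\|^2+\|u'\|^2-4\langle u,u'\rangle\ge0\qquad\text{and}\qquad\|P'(u'+u\circ B')\|^2\le5q,
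\]
where $P'$ is the average over $G'$-orbits.
\end{lemma}

\begin{proof}
We may assume that there is one orbit, and pass to the quotient by the central element $H_1H_2H_3$. The set then defines a covering of the space $M_{0,5}$ of ordered triples of distinct points of $\CC^\times$ up to scaling. Let $S$ be a connected component of the normalization of $\overline M_{0,5}$ in this covering, and let $N$ be its degree. It is a projective surface with quotient singularities, so intersection numbers are defined and the Hodge index theorem holds.

The boundary of $\overline M_{0,5}$ consists of ten $(-1)$-curves with normal crossings. The components over one of them are disjoint. They correspond to the orbits $O$ of the fundamental group of a punctured tubular neighborhood. Let $[O]$ be the component multiplied by its ramification index. By the projection formula $[O]^2=-|O|$, and over a crossing of two boundary curves $[O]\cdot[O']=|O\cap O'|$. So functions constant on these orbits define divisors, with intersection numbers given by $\ell^2$-products.

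Six of the boundary curves separate $0$ from~$\infty$. They form a hexagon, whose corners correspond to the six orders of the moduli of the three points. We identify the fiber at each corner with the given set. On three alternate sides the lowest point separates from the others, and we use $u$ to define a divisor there. On the other three sides the highest point separates, and we use~$u'$. Let $\Theta$ be the sum of these divisors, and let $\Xi$ be the pullback of the hexagon. Then $\Xi^2=6N$, and $\Theta\cdot\Xi=0$ because the six corner fibers of $S$ together cover the orbit evenly. Hence $\Theta^2\le0$. Each side has two corners, so the sum of $\Theta^2$ over all components $S$ is
\[
6\big(2\langle u,u'\rangle-\tfrac12\|u\|^2-\tfrac12\|u'\|^2\big)=-3q .
\]

The boundary curve on which the first two points collide meets two sides of the hexagon, those where the third point is far above or far below them. The function $v=P'(u'+u\circ B')$, restricted to the fiber of~$S$, defines a divisor $\Upsilon$ over it. We have $\Theta\cdot\Upsilon=\|v\|^2=-\Upsilon^2$ and $(\Upsilon\cdot\Xi)^2\le4N\|v\|^2$. The Cauchy--Schwarz inequality on $\Xi^\perp$ gives $\|v\|^4\le|\Theta^2|\cdot\frac53\|v\|^2$. Now sum over~$S$.
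\end{proof}

Let $Q_j$ be the projection onto the intersection of the ranges of $P_j$ and~$P_{j+1}$. The first inequality says that, modulo this intersection, the cosine of the angle between the two ranges is at most~$1/2$. In particular
\begin{equation}\label{eq:block}
\|(1-Q_j)f\|\le C\big(\|(1-P_j)f\|+\|(1-P_{j+1})f\|\big).
\end{equation}

\subsection{Slopes}

\begin{definition}
An \emph{$\eps$-system} on $\Omega_r$ assigns a real number, its \emph{slope}, to each particle of each configuration. Slopes are unchanged by twists and by the shift, and in each configuration they sum to zero. Writing $a_i$ for the slope of particle~$i$, we require
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $\|(1-P_j)a_i\|\le\eps$ for $i\notin\{j,j+1\}$,
\item\label{S2} $\|P_j(a_j-a_{j+1})\|\le\eps$.
\end{enumerate}
We put $\|a\|^2=\sum_i\|a_i\|^2$, and call the values of the functions in~\ref{S1} and~\ref{S2} \emph{defects}.
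\end{definition}

Up to defects, the total slope of a block of consecutive particles is unchanged by moves within the block. Together with~\ref{S2} this gives the following rule, again up to defects.
\begin{enumerate}[label=(S3)]
\item\label{S3} Two particles that are apart, or are both nodes, keep their slopes when they are exchanged.
\end{enumerate}

\begin{lemma}\label{la:bochner}
Let $0<\lambda\le1$ be an eigenvalue of $\sum_j(1-P_j)$ on the functions on $\Omega$ that are invariant under twists and the shift. Then $\Omega$ carries an $\eps$-system $a$ with $\eps\lesssim\sqrt\lambda$ and $1\lesssim\|a\|\lesssim1$.
\end{lemma}

\begin{proof}
Let $f$ be a real eigenfunction and put $e_j=(1-P_j)f$. Normalize by $\sum\|e_j\|^2=1$, so that $\|\sum e_j\|^2=\lambda$. Expanding the square gives
\[
\lambda=\sum_jq_j+\sum_{i-j\ne0,\pm1}\|(1-P_j)e_i\|^2,\qquad q_j=\tfrac12\|e_j\|^2+\tfrac12\|e_{j+1}\|^2+2\langle e_j,e_{j+1}\rangle .
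\]
We claim that $\|e_j+2(1-P_j)e_{j+1}\|^2\le3q_j$, and similarly with the two indices exchanged. Decompose the space orthogonally into lines and planes invariant under $P_j$ and~$P_{j+1}$. On a line the claim is immediate. On a plane, $e_j$ and $e_{j+1}$ are $s$ and $t$ times unit vectors whose product $c$ satisfies $|c|\le1/2$. There $(s+2ct)^2\le s^2+4cst+t^2=2q_j$.

Thus $(1-P_j)e_i$ equals $e_j$, $-e_j/2$ or $0$, up to $O(\sqrt\lambda)$, according as $i=j$, $i=j\pm1$ or neither. Define the $a_i$ by
\[
a_i-a_{i+1}=2e_i-\tfrac2n\textstyle\sum_je_j,\qquad\sum_ia_i=0 .
\]
Then~\ref{S2} is clear. Applying $1-P_j$ and solving gives $(1-P_j)a_i=(\delta_{i,j}-\delta_{i,j+1})e_j+O(n\sqrt\lambda)$, which is~\ref{S1}. The bounds for $\|a\|$ follow from the normalization.
\end{proof}

We fix this system. It induces slopes $a^{(r)}$ on $\Omega_r$, where a node receives the sum of the slopes of its two letters. The map $\Omega_{r+1}\to\Omega_r$ that regards the last node as two letters is at most $n$-to-one, so $\|a^{(r)}\|\lesssim1$.

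\begin{lemma}\label{la:fusion}
If $a^{(r)}$ is an $\eps$-system with $\eps\le1$, then $a^{(r+1)}$ is an $\eps'$-system with $\eps'\lesssim\sqrt\eps$.
\end{lemma}

\begin{proof}
Only pairs of particles that contain the last node need attention. Their moves are moves of three particles $j,j+1,j+2$ in~$\Omega_r$, so~\ref{S1} follows from~\eqref{eq:block}. For~\ref{S2} write $a=a^{(r)}$, let $s$ be the mean of the three slopes, and put
\[
u=(1-Q_j)P_{j+1}(a_j-s),\qquad u'=(1-Q_j)P_j(s-a_{j+2}).
\]
By~\ref{S1} and~\ref{S2}, these are within $O(n\eps)$ of $a_j-s$ and $s-a_{j+2}$. Hence $u-2u'$ and $u'-2u$ are within $O(n\eps)$ of $a_{j+2}-a_{j+1}$ and $a_{j+1}-a_j$. Therefore
\[
q=\langle u,P_{j+1}(u-2u')\rangle+\langle u',P_j(u'-2u)\rangle\lesssim\eps .
\]
Lemma~\ref{la:hodge} gives $\|P'(a_j\circ B'-a_{j+2})\|\lesssim\sqrt\eps$. Restrict this to the $G'$-orbits in which the cluster is a node. It says that the mean slope of the third particle is nearly the same below and above the node. As the total slope of the pair is nearly constant on the orbit, this is~\ref{S2}.
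\end{proof}

\subsection{Producing nodes}
Suppose that particles $j$ and $j+1$ are letters that are not apart. The component of the cover over their annulus that contains them has Euler characteristic~$-2$. It is either a sphere with four holes or a torus with two holes. We call the pair \emph{planar} or a \emph{handle} accordingly.

Let $v(\sigma)$ be the sum of the reciprocals of the cycle lengths of~$\sigma$. Put
\[
\xi_i=v(\sigma_i)-v(\sigma_{i-1}),\qquad K_j=P_j(\xi_j-\xi_{j+1})=2P_jv(\sigma_j)-v(\sigma_{j-1})-v(\sigma_{j+1}).
\]
The $\xi_i$ are bounded by~$2$, sum to zero, and satisfy~\ref{S1} exactly.

\begin{lemma}\label{la:curvature}
We have $K_j\le-1/(2d)$ for planar pairs, $K_j\le4$ for handles, and $K_j=0$ for all other pairs. The $G_j$-orbit of a handle contains a configuration with $\tau_j=\tau_{j+1}$.
\end{lemma}

\begin{proof}
If the particles are apart or one is a node, their two orders each fill half of the orbit, and $K_j=0$. The bound for handles is clear.

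In the planar case let $w_1,\dots,w_4$ be the lengths of the four boundary circles, taken positive at the bottom and negative at the top. The covers of $\CC^\times$ with these data are the functions $c\prod(z-p_i)^{w_i}$, so they form a connected family over~$M_{0,4}$. Near the boundary point of $M_{0,4}$ that pairs $p_1$ with~$p_l$, the ratio of the two critical values has a zero or pole of order $|w_1+w_l|$. So in the orbit the three decompositions into two pairs of pants occur with weights $|w_1+w_l|$, $l=2,3,4$, the lengths of the middle circles.

We compute the weighted sum of $v(\sigma_j)-\frac12v(\sigma_{j-1})-\frac12v(\sigma_{j+1})$. Each middle circle of nonzero length contributes~$1$. If boundary circle $i$ is paired with~$l$, it is a cycle of $\sigma_j$ exactly when $w_i$ and $w_i+w_l$ have opposite signs. Its total contribution is therefore $-\sum_{l\ne i}(w_i+w_l)/(2w_i)=-1$. The weighted sum is at most $3-4$, and the total weight is at most~$3d$.

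In a handle, $\tau_j$ and $\tau_{j+1}$ are chords of one cycle of~$\sigma_{j-1}$. Choose an element of the orbit for which the smaller cycle $A$ cut off by $\tau_j$ is as short as possible. The letter $\tau_{j+1}$ joins $A$ to the other piece. Twist it until it shares with $\tau_j$ its endpoint outside~$A$. It then equals $\tau_j$ or is a strictly shorter chord. In the second case a half turn makes it the lower letter, contrary to the choice.
\end{proof}

\begin{lemma}\label{la:descent}
If $r<10$ and $a^{(r)}$ is an $\eps$-system with $\eps\le1$, then $\|a^{(r)}\|^2\lesssim\|a^{(r+1)}\|^2+\eps$.
\end{lemma}

\begin{proof}
For each configuration regard $a=a^{(r)}$ and $\xi$ as vectors in~$\RR^k$. Let $a^j$ and $\xi^j$ be their orthogonal projections to the hyperplane where coordinates $j$ and $j+1$ agree. Let $I_{\mathrm{pl}}$ and $I_{\mathrm{ha}}$ be the sums of $|a^j|^2$ over all planar pairs and over all handles, in all configurations.

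We first show $\|a\|^2\lesssim I_{\mathrm{pl}}+I_{\mathrm{ha}}+\eps^2$. Fix a configuration and a particle. It touches at most three cylinders, so there is a letter that is not an end of any of them. Move this letter downwards by half turns, until the particle below it is a letter from which it is not apart. This takes at most $nd$ steps, because a cylinder has height at most~$d$. The fixed particle is apart from the moving letter whenever they meet. So it keeps its slope up to defects, by~\ref{S1} and~\ref{S3}, and it does not belong to the final pair. Each configuration is visited from $\lesssim1$ starting points, and summing gives the claim.

Next put $J_i=\xi_i|a|^2-a_i\,(a\cdot\xi)$. A direct computation gives
\[
J_j-J_{j+1}=(\xi_j-\xi_{j+1})\,|a^j|^2-(a_j-a_{j+1})\,(a^j\cdot\xi^j).
\]
The sum over $j$ of the left side is zero. The vector $\xi^j$ is $G_j$-invariant, and $a^j$ is so up to an error of norm $\lesssim\eps$. Summing over $\Omega_r$ and using~\ref{S2}, we get
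\[
\Big|\sum_j\sum_{\Omega_r}K_j\,|a^j|^2\Big|\lesssim\eps .
\]
By Lemma~\ref{la:curvature} this implies $I_{\mathrm{pl}}\lesssim I_{\mathrm{ha}}+\eps$.

Finally, the orbit of a handle has size $\lesssim1$ and contains a pair $\tau\tau$ supported in a single cycle of~$\sigma_{j-1}$. Deleting this pair preserves transitivity. So declaring it a node gives an element of $\Omega_{r+1}$, whose slope vector has length at least~$|a^j|$. Hence $I_{\mathrm{ha}}\lesssim\|a^{(r+1)}\|^2+\eps^2$.
\end{proof}

\subsection{Vanishing of slopes}

\begin{lemma}\label{la:vanishing}
If $a^{(0)},\dots,a^{(10)}$ are $\eps$-systems, then $\|a^{(10)}\|\lesssim\eps$.
\end{lemma}

\begin{proof}
We first argue as if all defects were zero, and account for them at the end.

\emph{Step 1. In a configuration with at least two nodes, all nodes have the same slope, and no slope depends on the positions or transpositions of the nodes.}
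The monodromy group is~$S_d$. So by carrying one node around the torus we can give it any position and any transposition, without changing anything else. By~\ref{S1} and~\ref{S3} the other nodes keep their slopes. Thus the slope of a node depends only on its own position among the letters and its own transposition. Half turns within four letters change $\tau\tau\,\tau'\tau'$ into $\tau\tau\,\tau''\tau''$ with $\tau''=\tau\tau'\tau$, and they preserve the total slope. So the slope of a node does not depend on its transposition. Now consider the $G_j$-orbit of a node and a letter. Up to twists of the letter it arises by moving the node alone. By~\ref{S2} the node has the same slope on both sides of the letter, and hence the letter keeps its slope too.

\emph{Step 2. Relations among inserted letters.}
Fix the letters of an element of~$\Omega_{10}$, and a place between two consecutive letters, with horizontal monodromy~$\sigma$. Given a word $W$ of at most six transpositions, insert $W$ followed by its reverse at this place, as letters, and keep $10-|W|$ nodes. This configuration is built by repeatedly moving a node to the middle and regarding it as two letters. By Step~1 the nodes have a slope $2m$ independent of~$W$, and extending $W$ does not change the slopes of the letters already present. Write $m+\phi(W)$ for the slope of the last letter of~$W$. The following rules hold.
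\begin{enumerate}[label=(\alph*)]
\item $\phi(W\tau)$ is unchanged when $\tau$ is conjugated by~$\sigma W$.
\item $\phi(W\tau\tau)=-\phi(W\tau)$.
\item A half turn on two consecutive letters of a word preserves the sum of their slopes, and the slopes of all its other letters.
\item If the last two letters of $W\tau'\tau$ are apart, then $\phi(W\tau'\tau)=\phi(W\tau)$.
\item As the pair $(\tau',\tau'')$ runs over the $G_j$-orbit of a pair $\tau\tau$ placed after~$W$, the mean of $\phi(W\tau')$ is zero.
\end{enumerate}
Here (a) is twist invariance, (b) holds because $\tau\tau$ is a node, and (c) and (d) follow from~\ref{S1} and~\ref{S3}. For~(e), place a further node $\tau'\tau'$ just below the pair $(\tau',\tau'')$. Its lower letter has slope $m+\phi(W\tau')$, as we see from~\ref{S1} by moving the pair back to~$\tau\tau$. Now regard the upper two of the three equal letters $\tau'$ as the node, and carry it away. By Step~1 the lower letter of the pair has slope $m+\phi(W\tau')$ too. The pair has total slope~$2m$, so (e) is~\ref{S2}.

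\emph{Step 3. The function $\phi$ vanishes on single letters.}
For a cycle $A$ of $\sigma W$ of length $l\ge2$, let $\tau$ split off one point from~$A$, leaving a cycle~$A'$. Put $\chi(W,A)=\phi(W\tau)$, which by~(a) does not depend on the point. Apply (e) to the pair $\tau\tau$ placed after~$W\tau$. This pair is planar, with boundary lengths $l-1$ and $1$ at both ends. By the proof of Lemma~\ref{la:curvature}, the lower letter merges the fixed point into $A'$ with weight~$l$, and splits a point off $A'$ with weight~$l-2$. Using (a) and (b) we obtain
\begin{equation}\label{eq:recursion}
l\,\chi(W,A)=(l-2)\,\chi(W\tau,A'),
\end{equation}
where the right side is zero for $l=2$.

Let $|W|\le2$ and $A=(1\,2\cdots l)$. For $1\le j<l$ let $\pi_j$ be the transposition that splits $A$ into $A_j=(1\cdots j)$ and the rest. Put $\chi_j=\chi(W\pi_j,A_j)$ for $2\le j<l$, and $\chi_l=\chi(W,A)$. For $2\le j<l$, consider the following two words of length two: apply $\pi_j$ and then split off the point~$j$; apply $\pi_{j-1}$ and then split off the point~$j$. They have the same product, a $3$-cycle, and so they are related by half turns. By (c), (d) and~\eqref{eq:recursion} we get $\chi_2=0$ and $j\chi_j=(j-2)\chi_{j-1}$ for $3\le j\le l$. Hence $\chi(W,A)=0$ for $|W|\le2$.

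For $|W|\le1$, rule (c) for the same two words now gives $\phi(W\pi_j)=\phi(W\pi_{j-1})$, and $\phi(W\pi_1)=0$. So $\phi(W\tau)=0$ whenever $\tau$ splits a cycle of~$\sigma W$. If instead $\tau$ merges two cycles of~$\sigma$, then $\phi(\tau)=-\phi(\tau\tau)=0$.

\emph{Step 4. Conclusion.}
The argument with three equal letters shows that an original letter $\tau$ has slope $m+\phi(\tau)=m$. The slopes sum to zero, so $m=0$ and all slopes vanish.

In the presence of defects, this argument writes each slope of $\omega\in\Omega_{10}$ as a linear combination of $\lesssim1$ defects with coefficients $\lesssim1$. Indeed, each transport of a node takes $\lesssim1$ moves, and the two recursions have length at most $d$ and factors at most~$1$. Every configuration used arises from $\omega$ by a bounded number of operations of two kinds: applying an element of some~$G_j$, or deleting and reinserting at most twenty letters that form blocks with trivial product. These operations are reversible, and each can be done in $\lesssim1$ ways. So each defect is used for $\lesssim1$ elements~$\omega$, and summing squares proves the lemma.
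\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hurwitz}]
Let $\lambda$ be as in Lemma~\ref{la:bochner}, and suppose that it is less than a large negative power of~$nd$. By Lemma~\ref{la:fusion} all $a^{(r)}$ are $\eps$-systems with $\eps\lesssim\lambda^{1/2048}$. Lemmas~\ref{la:descent} and~\ref{la:vanishing} give $1\lesssim\|a\|^2\lesssim\eps$. Hence $\lambda\gtrsim1$ in any case. By transitivity the eigenvalue zero belongs only to constants.

Now let $F$ have mean zero, and let $\mathcal E$ be the double sum in the theorem. The twists commute with each other and are permuted by the shift. The orbits of each twist, of the shift and of each $G_j$ have size $\lesssim1$. So the projection $F_0$ of $F$ to the invariants of twists and shift satisfies $\|F-F_0\|^2\lesssim\mathcal E$ and $\sum_j\|(1-P_j)F_0\|^2\lesssim\mathcal E$. The eigenvalue bound gives $\|F_0\|^2\lesssim\mathcal E$.
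\end{proof}

\section{From Hurwitz spaces to the stratum}\label{sec:transfer}

The goal of this section is Proposition~\ref{prop:poincare}, a Poincar\'e inequality for~$\mu$. To apply Theorem~\ref{thm:hurwitz} we must evaluate a function near every cover, including the very degenerate ones, without losing an exponential factor in the measure.

Let $\cC$ be the stratum of surfaces of all areas with labelled simple zeros $z_1,\dots,z_n$. It carries the finite measure $\mathfrak m=e^{-\area}\de x\de y$, where $V_\ZZ$ has covolume one. Functions on $\cH$ are extended to $\cC$ by scale invariance. We divide $\mathfrak m$, and the measures $\nu$ and $\nu_\Omega$ below, by the total mass of~$\mathfrak m$. An \emph{$L$-step} is a pair of points of $\cC$ joined by a stable or unstable path of length at most $L$ that consists of $1/L$-thick surfaces.

\begin{proposition}\label{prop:poincare}
There are $t_0\ge0$ and $L\in[n^4,n^C]$ with the following property. Let $f\in\rmL^2(\cH)$ be real, and suppose that
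\begin{equation}\label{eq:steps}
\int|f(X)-f(X')|^2\de\lambda(X,X')\le1/L
\end{equation}
for every measure $\lambda$ on $L$-steps with both marginals at most~$\mathfrak m$. Then for some $b\in\RR$,
\[
\int_{\sys(g_{t_0}X)\ge n^{-4}}|f-b|^2\de\mu\le1/100 .
\]
\end{proposition}

We fix such an $f$ and put $\delta=n^{-10}$. We choose parameters
\[
1/\rho,\qquad Y_0=e^{t_0},\qquad d,\qquad Y=e^{t_1},\qquad L
\]
in this order, with $d$ prime. Each is comparable to a fixed power of $n$ whose exponent is large in terms of the previous ones. The exponents implicit in $\lesssim$ never depend on the choice of~$L$. In bounds for widths, heights and inradii they do not depend on the choice of $Y$ either.

\subsection{Horizontally periodic surfaces}
Let $Z\subset\cC$ be the set of surfaces on which $y$ takes a value in $(j-i)/n+\ZZ$ on every path from $z_i$ to~$z_j$. Locally $y$ ranges over a coset of $V_\ZZ$, and we give $Z$ the measure $\nu=\sum_ye^{-\area}\de x$.

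A surface in $Z$ is a union of $3g-3$ horizontal cylinders. These are the edges of a directed trivalent graph $\Gamma$ on the zeros. To be able to refer to individual edges, we number the horizontal saddle connections in all possible ways. This changes the densities below by one common factor, which we suppress. The surface is determined by $\Gamma$ and by the following data: the widths~$w_e$, which form a positive circulation on $\Gamma$ and range over a space of dimension~$g$; the twists in $\RR/w_e\ZZ$; and the heights $h_e\in\theta_e+\ZZ_{\ge0}$, where $\theta_e\in[1/n,1)$ is fixed by the labels. Under $\nu$ the widths have density
\[
p_\Gamma(w)=\prod_e\frac{w_e\,e^{-\theta_ew_e}}{1-e^{-w_e}} .
\]
Given the widths, the twists are uniform and the heights have weights proportional to $e^{-w_eh_e}$, all independently. The point of summing over heights is that $\log p_\Gamma$ is $1$-Lipschitz in each~$w_e$, even near $w_e=0$. Let $\bar Z$ be the space obtained by forgetting the heights, and let $\bar\nu$ be the image of~$\nu$. Once a marking is chosen, we denote points of $\bar Z$ by their class $x\in V$.

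Put $\beta=D/d$. The points of $Z$ with $x\in\beta V_\ZZ$ and area $D$ are the simply branched covers of degree $d$ of $\CC/(\beta\ZZ+i\ZZ)$ with equally spaced branch points on a vertical circle. We identify them with $\Omega$, write $\omega=(x_\omega,y_\omega)$, and let $\nu_\Omega$ give mass $\beta^De^{-D}$ to each. Summing over twists and heights shows that
\begin{equation}\label{eq:discrete}
\nu_\Omega(\text{graph }\Gamma,\ \text{widths }w)\le\beta^g\,p_\Gamma(w).
\end{equation}
All widths of $\omega\in\Omega$ are at most~$nD$. When a random object is attached to each~$\omega$, its \emph{law} means the sum of its distributions with the weights~$\nu_\Omega(\omega)$.

For any horizontally periodic surface, the lengths of the horizontal saddle connections form a positive circulation on a directed graph whose vertices are the cylinders. Together with the twists, measured along shortest saddle connections crossing the cylinders, they give coordinates on~$V$. We measure inradii in these coordinates. Choose a positive integer circulation $c_*$ with entries $O(n)$ and a basis $c_j$ of fundamental cycles, both depending only on the cylinder diagram. Define a random vector $A(\delta)\in V$ as follows. Its lengths are $\delta(10n\,c_*+\sum_jU_jc_j)$ with $U_j$ uniform in $[0,1]$, its twists are uniform in $[0,n^5]$, and all these variables are independent. Adding $A(\delta)$ increases every length by an amount between $2\delta$ and $Cn^2\delta$. If the widths are $O(n^2)$, it makes the twists uniform up to a factor~$2$ in their joint density.

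\subsection{Thickening}
All points of $\bar Z$ used below have widths between $w_{\min}\gtrsim1$ and~$O(n^2)$. Call $z\in Z$ \emph{good} if its heights are at most $h_{\max}=1+n/w_{\min}$ and the saddle connections with
\begin{equation}\label{eq:short}
|y(\gamma)|\le n^4,\qquad|x(\gamma)|\le n^4Y^{-2}
\end{equation}
span a space of dimension at most one. Let $B_z=\{c\in V:\|c\|_{g_{t_1}z}\le Y/D\}$.

Given $x\in\bar Z$, choose heights according to their conditional distribution under~$\nu$, which gives $z\in Z$. Then choose $c$ uniformly in $B_z\cap\{|\langle x,c\rangle|\le1\}$. We call $z+ic$ the \emph{thickening} of~$x$, and write $\Phi(x)=f(z+ic)$. The sections of a symmetric convex body are largest at the center. So for good $z$ the slab contains a fraction $\gtrsim1$ of~$B_z$.

\begin{lemma}\label{la:thickening}
Let $z$ be a random good point with law $\lesssim\nu$. Given $z$, let $c$ have density $\lesssim1/\vol(B_z)$, supported in $(1+C/D)B_z\cap\{|\langle x,c\rangle|\le2\}$. Then the law of $z+ic$ is $\lesssim\mathfrak m$.
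\end{lemma}

\begin{proof}
The density at a point $X$ is a sum over the good points $z=X-ic$ from which it can arise. These have comparable weights $e^{-\area}$ and comparable $\vol(B_z)$. Fix one of them and put $B=(1+C/D)B_z$, with a larger~$C$. It suffices to show that any coset of $V_\ZZ$ has $\lesssim\vol(B)$ points in~$B$. Apply Lemma~\ref{la:basis} to $g_{t_1}z$ with $s=n^4/Y$. It gives a basis with $c_2,\dots,c_D\in D^{-2}B$ and $c_1\in n^CB$. The number of points is at most
\[
\vol\Big(B+\sum_j[0,1]c_j\Big)\le\vol\big((1+1/D)B+[0,1]c_1\big)\lesssim\vol(B).\qedhere
\]
\end{proof}

The next lemma says that points which are not good behave like a set of codimension two, so that random paths avoid them.

\begin{lemma}\label{la:walls}
Let $x$ be uniform in a convex set $Q\subset V$ with inradius $\gtrsim1$ and with coordinates $\lesssim1$, on which the widths are in the range above. Then $z$ fails to be good with probability at most $n^CY^{-4}+2ne^{-n}$, where $C$ does not depend on the choice of~$Y$.
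\end{lemma}

\begin{proof}
The second term bounds the probability of a height above~$h_{\max}$. Condition on heights at most~$h_{\max}$. The surfaces are then $n^{-C}$-thick, and the logarithm of the density of $x$ is Lipschitz with constant $\lesssim1$. A small dilation of $Q$ shows that, for some $r\gtrsim1$, this density has total mass $O(1)$ on the $r$-neighborhood of~$Q$.

Divide the leaf into plaques at an irrational scale $\ell\lesssim1$ larger than $h_{\max}$ and~$n^4$. Put $\eps=n^4Y^{-2}$. If two independent classes satisfy~\eqref{eq:short}, then by~\ref{P2} two linearly independent rectangle widths $w_e,w_{e'}$ are at most~$\eps$. By~\ref{P1} there are directed cycles $c,c'$ whose values on $(w_e,w_{e'})$ are independent vectors in $\{0,1\}^2$. They are dual to closed curves made of $O(n)$ straight segments of length $\lesssim1$, so their norms are $\lesssim1$. Translate the set $Q\cap\{w_e,w_{e'}\le\eps\}$ in this plaque by $2\eps(jc+j'c')$, for integers $0\le j,j'\le n^{-C}/\eps$. The translates are disjoint, have comparable mass, and lie in the same plaque and in the $r$-neighborhood of~$Q$. Summing over plaques and over the $O(n^2)$ pairs in each gives the bound $n^C\eps^2$.
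\end{proof}

\subsection{A function on the Hurwitz space}
We define $F(\omega)$ to be a median of $\Phi(x_\omega+A)$, where $A=A(\delta)$ is the random vector for the diagram of~$\omega$.

\begin{lemma}\label{la:path}
For $\omega$ in a subset of $\Omega$, let $\zeta$ be uniform in a convex subset of $V$ depending on~$\omega$, with inradius $\gtrsim1$ and coordinates $\lesssim1$. Suppose that $\zeta$ changes widths by at most $\delta/n$, that the widths of $x_\omega+\zeta$ are $\gtrsim1$, and that the law of $x_\omega+\zeta$ is $\lesssim\bar\nu$. Then for each $\omega$ there is an event $\mathcal A_\omega$ of probability at least~$2/3$, on which the point $z$ over $x_\omega+\zeta$ is good, such that
\[
\sum_\omega\nu_\Omega(\omega)\,\mathbb E\big[|\Phi(x_\omega+\zeta)-F(\omega)|^2;\ \mathcal A_\omega\big]\lesssim1/L .
\]
\end{lemma}

\begin{proof}
Take $A$ independent of~$\zeta$. Join $x_\omega+\zeta$ to $x_\omega+A$ by three linear segments: add the twists of~$A$, add the lengths of~$A$, and subtract~$\zeta$.

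At each time the law of the point is $\lesssim\bar\nu$. On the first segment this holds because twisting preserves~$\bar\nu$. On the other two the twists are nearly uniform, so only the widths matter. On the second we add to the widths a small positive vector whose distribution depends only on~$\Gamma$, and $\log p_\Gamma$ is Lipschitz. On the third the widths have density at most~$\delta^{-g}$, supported in a box of side $\delta(1+2/n)$ in fixed position relative to the widths of~$\omega$. A given point lies in $O((\delta/\beta)^g)$ of these boxes, and we conclude by~\eqref{eq:discrete}. Moreover, at each time one of $\zeta$ and $A$ has coefficient one. So Lemma~\ref{la:walls} applies after conditioning on the other.

Cut the path into $n^CY^2$ equal pieces, and thicken each division point independently. Let $x$ and $x+v$ be consecutive division points, with thickenings $z+ic$ and $z'+ic'$. We pass from $z+ic$ to $z+v+ic$ along an unstable segment. We continue to $z'+ic'$ along a stable path, by removing~$c$, changing the heights, and adding~$c'$. For heights at most $h_{\max}$ we have $\|v\|_z\le n^{-C}Y^{-2}$. Hence $|\langle v,c\rangle|\le1$, the distance from $g_{t_1}z$ to $g_{t_1}(z+v)$ is at most $D^{-2}$, and the probabilities of given heights at $x$ and at $x+v$ agree up to a factor~$2$.

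By Lemma~\ref{la:walls} and the choice of~$Y$, for each $\omega$ all the points $z$ and $z+v$ are good with probability at least~$9/10$. On this event all our moves are $L$-steps, and their marginals are $\lesssim\mathfrak m$ by Lemma~\ref{la:thickening}. By~\eqref{eq:steps} the squared difference between the initial value $\Phi_0$ and the final value $\Phi_1$ has integral $\lesssim1/L$ over this event.

Let $\mathcal A_\omega$ consist of the initial data for which the conditional probability of failure is at most~$3/10$. It has probability at least~$2/3$. The value $\Phi_1$ is independent of the initial data and has median~$F(\omega)$. So on $\mathcal A_\omega$, with conditional probability at least~$1/5$, the path is good and $|\Phi_0-F(\omega)|\le|\Phi_0-\Phi_1|$.
\end{proof}

\begin{lemma}\label{la:energy}
For each standard generator~$s$ we have $\int|F(s\omega)-F(\omega)|^2\de\nu_\Omega\lesssim1/L$.
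\end{lemma}

\begin{proof}
Realize $B_i$ by moving one branch point horizontally by~$\beta/2$, exchanging the heights of the two branch points, and moving back. Let $\omega_0$ be the surface at the moment when the heights agree. A set $J$ of at most two cylinders of $\omega$ has collapsed in~$\omega_0$. For twists and for the shift take $\omega_0=\omega$ and $J=\emptyset$. Let $A_0=A(\delta^2)$ be the random vector for the diagram of~$\omega_0$. The class $x=x_{\omega_0}+A_0$ defines a point of $\bar Z$ with the graph $\Gamma$ of~$\omega$, and another with the graph of~$s\omega$.

The first point has law $\lesssim\bar\nu$. Indeed, there are boundedly many diagrams of $\omega_0$ for given $\Gamma$ and~$s$. Fix one. Its lengths are unimodular coordinates for the widths of $\Gamma$ together with the twists along~$J$, and the lengths of $\omega_0$ lie in one coset of $\beta$ times the integer lattice. By~\eqref{eq:discrete} the lengths of $x$ have density $O(\beta^{-|J|}p_\Gamma)$, while the remaining twists are nearly uniform. The same holds for the second point. Since $x_{\omega_0}$ differs from $x_\omega$ and from $x_{s\omega}$ only by twists, Lemma~\ref{la:path} applies to both.

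The two events it provides hold simultaneously with probability at least~$1/3$. The two thickenings are then joined, up to a fixed relabelling of the zeros, by a stable path: remove~$c$, shrink the cylinders in $J$ to height zero, open the new cylinders, adjust the heights, and add~$c'$. All lengths in the diagram of $\omega_0$ are at least $\delta^2$ along this path, so it is an $L$-step. We conclude by Lemma~\ref{la:thickening} and~\eqref{eq:steps}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poincare}]
By Theorem~\ref{thm:hurwitz} and Lemma~\ref{la:energy} there is $b$ with $\int|F-b|^2\de\nu_\Omega\lesssim1/L$. It remains to compare $F$ with~$f$ on the thick part.

For $X\in\cC$ of area $O(n)$ with $\sys(g_{t_0}X)\ge n^{-4}/2$, put
\[
B(X)=\{X+a+ic:\ \|a\|_{g_{t_0}X}\le\rho/Y_0,\ \|c\|_{g_{t_0}X}\le\rho Y_0\}.
\]
In this proof the exponents in $n^C$ are independent of all our parameters. The area varies by at most $n^C\rho\le1$ on $B(X)$. By Lemma~\ref{la:basis}, $V_\ZZ$ has a basis $c_j$ of norm at most $n^C$ at $g_{t_0}X$. So the lattice $\beta V_\ZZ\oplus iV_\ZZ$ has a fundamental domain that fits in $B(X)$ shrunk by a factor~$\rho^2$.

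Let $\mathfrak m_0$ be the law of a uniform point $(x,y)$ of $B(\omega)$, where $\omega$ runs over the covers for which $B(\omega)$ is defined. Counting lattice points shows that $\mathfrak m_0\lesssim\mathfrak m$, and that $(x,y_\omega)$ has law $\lesssim\nu$. Hence Lemma~\ref{la:path} applies to $\zeta=x-x_\omega$, and on $\mathcal A_\omega$ the point $(x,y)$ is one $L$-step from the thickening of~$x$. Two independent points of $B(\omega)$ are joined by two $L$-steps, through a point that is again uniform. By~\eqref{eq:steps} we can therefore remove the restriction to $\mathcal A_\omega$, and we get $\int|f-b|^2\de\mathfrak m_0\lesssim1/L$.

Let $\cK$ be the set of $X$ with $\sys(g_{t_0}X)\ge n^{-4}$ and area in $[D,D+\rho^2]$. We claim that $\mathfrak m\lesssim\mathfrak m_0$ on~$\cK$. It suffices to find $\gtrsim\beta^{-D}\vol B(X)$ points of $\Omega$ in $B(X)$ shrunk by the factor $1-1/D$. Shrink by $1-2/D$ instead, and impose $|\langle a,y\rangle+\langle x,c\rangle|\le\rho^2$. This retains a fraction $\gtrsim1$ of the volume. Rounding gives the required number of points $(x',y')\in Z$ with $x'\in\beta V_\ZZ$ and with area within $n^C\rho^2$ of~$D$.

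We correct the area in three moves. Number the basis so that $\langle c_1,c_2\rangle=\pm1$. First add to $y'$ multiples of $c_1$ and $c_2$ with coefficients at most $\sqrt{Y_0}$, to make the integers $\langle c_1,y'\rangle$ and $\langle c_2,y'\rangle$ coprime. This is possible because they are at most $n^CY_0$, and the gaps between the integers coprime to $q\ne0$ are $O(|q|^{1/4})$. Next, since the area is about~$D$, some basis vector has $|\langle c_j,y'\rangle|\ge n^{-C}Y_0$. Adding to $x'$ a multiple of $\beta c_j$ of norm at most $n^C\rho^2/Y_0$ brings the area within $n^C\beta Y_0$ of~$D$. The area lies in $\beta\ZZ$, so finally multiples of $\beta c_1$ and $\beta c_2$ with coefficients at most $n^CY_0^2$ make it equal to~$D$. The total displacement lies in $B(X)$ shrunk by $1/D$, and the correction is $\lesssim1$-to-one. This proves the claim.

Under $\mathfrak m$ the area is independent of the rescaled surface, and it lies in $[D,D+\rho^2]$ with probability $\gtrsim1$. So the integral in the proposition is $\lesssim1/L$, which is at most $1/100$ by the choice of~$L$.
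\end{proof}

\section{The spectral gap of the foliated Laplacian}\label{sec:gap}

We now prove Theorem~\ref{thm:main}. We introduce the noise, show in Proposition~\ref{prop:dissipation} that it dissipates functions that are nearly constant on large plaques, and show in Lemma~\ref{la:regularity} that it preserves regularity on small plaques. Norms of functions are $\rmL^2(\mu)$-norms. We keep $L$ from Proposition~\ref{prop:poincare} and $\kappa$ from Lemma~\ref{la:diam}. In this section $\delta=L^{-2}$, and $\rho$ is a large fixed power of~$\delta$.

\subsection{Noise along stable leaves}
For $X\in\cH$ let $c$ range over the hyperplane $\langle x,c\rangle=0$, with its Lebesgue measure~$\mathrm dc$. The map $(X,c)\mapsto(X+ic,-c)$ preserves $\mathrm d\mu\de c$. Let $\chi(X)$ be $0$ for $\sys(X)\le\delta/2$, be $1$ for $\sys(X)\ge\delta$, and be linear in the systole in between. Let $k(X,\cdot)$ be $\chi(X)$ times the probability density proportional to $(1-\|c\|_X/\rho)_+$. Put
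\[
\cQ(u)=\iint|u(X+ic)-u(X)|^2\,k(X,c)\de c\de\mu(X).
\]
Since $\int k(X+ic,-c)\de c\le2$, we have $\cQ(u)\le6\|u\|^2$. Let $S$ be the self-adjoint operator with $\langle(1-S)u,u\rangle=\cQ(u)/6$, so that $0\le S\le1$. Explicitly,
\begin{equation}\label{eq:S}
(S-1)u(X)=\frac16\int\big(u(X+ic)-u(X)\big)\big(k(X,c)+k(X+ic,-c)\big)\de c .
\end{equation}
We also use the time average $Mu=\int(1-|s|)_+\,u\circ g_s\de s$. Both operators preserve the mean.

\begin{proposition}\label{prop:dissipation}
There are $\eta\in[n^{-C},1/4]$ and $T_0\le n^C$ such that every real $u$ of mean zero with $\|u-E_{-T_0}u\|\le\eta\|u\|$ satisfies $\|SMu\|\le(1-\eta)\|u\|$.
\end{proposition}

\begin{proof}
Suppose that this fails for some $u$ of norm one. The spectral theorem, for the flow and for~$S$, gives
\begin{equation}\label{eq:almost}
\|u\circ g_s-u\|^2\le C(1+s^2)\eta,\qquad\cQ(u)\le C\eta .
\end{equation}
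Take $T_1\le n^C$ from Lemma~\ref{la:contraction} with $\theta=L^{-2}$ and $N=e^{4L}$. Put $T_0=T_1+\log(3L)$ and $f=u\circ g_{T_1}$. Then $f$ is within $\eta$ of a function that is constant on plaques at scale $1/(3L)$. In particular
\begin{equation}\label{eq:mass}
\int_{\mathcal A} f^2\de\mu\le2\eta^2+2\sup\PP(\mathcal A\mid\cF_0)\qquad\text{for every event }\mathcal A .
\end{equation}
We verify~\eqref{eq:steps} when $\eta$ is a large negative power of~$L$. Areas on an $L$-step lie between $L^{-3}$ and~$L$. By~\eqref{eq:almost} we may thus, at negligible cost, normalize the area of an unstable step by scaling $x$ alone, and that of a stable step by scaling $y$ alone. The marginals are then at most~$\mu$.

The ends of an unstable step lie in one plaque at scale $1/(3L)$, so these steps contribute $O(\eta^2)$. For stable steps, call $X$ \emph{contracting} if it satisfies the conclusion of Lemma~\ref{la:contraction} and $\sys(g_{T_1}X)\ge2\delta$. By Lemma~\ref{la:thin} and~\eqref{eq:mass}, steps with no contracting end contribute $O(n^3L^{-2})$.

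Suppose that the end $X$ is contracting. Every point of the normalized path has periods $x+i(y+c)$ with $\langle x,c\rangle=0$ and $\|c\|_X\le L^Ce^L$. By~\eqref{eq:thick} we can write $c=c_0+\lambda x$ with $c_0\in V_0$ and $\|c_0\|_X,|\lambda|\le e^{2L}$. Hence $\|e^{-T_1}c\|_{g_{T_1}X}\le e^{-L}$. So the images of the two ends under $g_{T_1}$ are joined by a stable segment of norm at most~$e^{-L}$. Their kernels $k$, as measures on the leaf, have mass at least $1/2$ in common. These steps therefore contribute $O(\cQ(u))=O(\eta)$. This proves~\eqref{eq:steps}.

By Proposition~\ref{prop:poincare}, $f$ is within $1/10$ of a constant on $\{\sys(g_{t_0}X)\ge n^{-4}\}$. By Lemma~\ref{la:thin} and~\eqref{eq:mass} the complement has mass $O(1/n)$, both for $\mu$ and for $f^2\mu$. This is impossible for a function of mean zero and norm one.
\end{proof}

\subsection{Regularity along unstable leaves}
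Put $[u]=\sup_{t\ge0}e^{\kappa t/4}\|u-E_tu\|$ and $\|u\|_*=\|u\|+[u]$. Exponential constants are harmless here, because the flow removes them in polynomial time. From now on $\Lambda$ denotes a bound of the form $\exp(n^C)$.

\begin{lemma}\label{la:regularity}
We have $[SMu]\le\Lambda\|u\|_*$.
\end{lemma}

\begin{proof}
Write $u=E_0u+\sum_{s\ge1}(E_s-E_{s-1})u$ and sum a geometric series. This reduces the lemma to the bound
\[
\|(1-E_t)SMu\|\le\Lambda e^{-\kappa(t-s)/2}\|u\|
\]
for $\cF_s$-measurable~$u$, $s\ge0$. We may assume that $t-s$ exceeds a large power of~$n$.

The functions $v=Mu$ and $\bar u=\int_{-2}^2|u\circ g_r|\de r$ are $\cF_{s+2}$-measurable. They satisfy $|v|\le\bar u$, and $|v\circ g_r-v|\le|r|\bar u$ for $|r|\le1$. We have to estimate $(1-E_t)h$ for $h=(S-1)v$. If $\sys(X)\ge\delta/4$, let $u^*(X)$ be $\bar u(X)$ plus the mean of $\bar u(X+ic)$ over $\|c\|_X\le2\rho$. Otherwise let $u^*(X)=0$. Then $|h|\le\Lambda u^*$ and $\|u^*\|\le C\|u\|$.

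Put $\eps=\Lambda e^{-\kappa(t-s)}$. Let $\sys(X)\ge\delta/4$, and let $X'=X+a\in\cP_t(X)$ with $\|a\|_X\le\eps$. For $\|c\|_X\le2\rho$ put $q=1+\langle a,c\rangle$. By~\eqref{eq:thick} and the choice of~$\rho$, $|q-1|\le\|a\|_X/2$. We claim that
\begin{equation}\label{eq:holonomy}
X''=\big((x+a)/q,\ y+c\big)\in\cP_{t-1}(X+ic).
\end{equation}
Indeed, a vertical saddle connection persists along a stable segment, and removing $c$ changes its length by a factor less than~$2$. So one of length at most $2e^{t-1}$ on the segment from $X+ic$ to $X'+ic$ would give one of length less than $2e^t$ between $X$ and~$X'$.

We have $g_{\log q}X''=X'+ic'$, where $y+c'=(y+c)/q$. By~\eqref{eq:holonomy}, $|v(X'+ic')-v(X+ic)|\le\eps\bar u(X+ic)$. The substitution $c\mapsto c'$ has Jacobian $1+O(\Lambda\eps)$. It changes the kernel in~\eqref{eq:S} by at most $\Lambda\eps$ times the uniform density on the ball of radius~$2\rho$. Hence
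\begin{equation}\label{eq:lipschitz}
|h(X')-h(X)|\le\Lambda\eps\,u^*(X).
\end{equation}

Call $X$ \emph{wide} if $\sys(X)\ge\delta/4$ and $\diam_t(X)>\eps$. For wide $X$ we can take $\|a\|_X=\eps/2$ above, and then~\eqref{eq:holonomy} shows $\diam_{t-1}(X+ic)\ge\eps/8$ for all $\|c\|_X\le2\rho$. Since $\bar u$ is $\cF_{s+2}$-measurable, Lemma~\ref{la:diam} gives
\[
\int_{\text{wide}}h^2\de\mu\le\Lambda e^{-\kappa(t-s)}\|u\|^2 .
\]
Finally, $2\|(1-E_t)h\|^2$ is the mean of $|h(X)-h(X')|^2$ over independent points of a common polytope~$\cP_t$. For such a pair, either~\eqref{eq:lipschitz} applies at one of the two points, or each of them is wide or a zero of~$h$. This proves the bound.
\end{proof}

\subsection{Decay of correlations}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cL u=(SMu)\circ g_{-T}$. By~\eqref{eq:filtration} and Lemma~\ref{la:regularity},
\[
\|(1-E_t)\cL u\|\le\Lambda e^{-\kappa(t+T)/4}\|u\|_*\qquad\text{for }t\ge-T .
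\]
We can thus choose $2\le T\le n^C$ so that both $[\cL u]$ and $\|(1-E_{-T_0})\cL u\|$ are at most $\eta^2\|u\|_*$. Let $u$ be real of mean zero. Either $\|\cL u\|\le\|u\|_*/2$, or Proposition~\ref{prop:dissipation} applies to~$\cL u$. In both cases $\|\cL^2u\|\le(1-\eta)\|u\|_*$, and therefore
\begin{equation}\label{eq:decay}
\|\cL^2u\|_*\le(1-\eta/2)\|u\|_* .
\end{equation}

Let $f$ be a real, rotation invariant, compactly supported Lipschitz function of mean zero, and put $f_t=f\circ g_t$. Implicit constants may now depend on $f$ and~$g$. Lemma~\ref{la:diam} shows that $[f]<\infty$. If $k(X,c)\ne0$, a quarter turn takes $X$ and $X+ic$ into one plaque at scale~$\delta/10$. It also takes $f_t$ to~$f_{-t}$. Hence for large~$t$,
\[
\|(S-1)f_t\|^2\le\cQ(f_t)\le C\|(1-E_{t+\log(\delta/10)})f\|^2=O(e^{-\kappa t/2}).
\]
We have $\langle\cL u,f_t\rangle=\langle u,MSf_{t+T}\rangle$. Applying this $j$ times and removing the factors $S$ one at a time gives
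\[
\langle\cL^jf,f_{jT}\rangle=\langle f,M^jf_{2jT}\rangle+O(je^{-\kappa jT/8}).
\]
By~\eqref{eq:decay} there is $\alpha\in[n^{-C},1/4]$, independent of~$f$, with
\begin{equation}\label{eq:correlation}
\langle f,M^jf_{2jT}\rangle=O(e^{-3\alpha jT}).
\end{equation}

The left side is an average of $\langle f,f_t\rangle$ over times $jT\le t\le3jT$. Now $\langle f,f_t\rangle=\int\varphi_\lambda(t)\de\sigma_f(\lambda)$, where $\sigma_f$ is the spectral measure of $f$ for $-\LapFol$ and $\varphi_\lambda$ is the spherical function, see \cite[Section~3]{AG13}. For $\lambda\ge1/4$ we have $|\varphi_\lambda(t)|\le C(1+t)e^{-t}$. For $\lambda=(1-s^2)/4$ with $0<s\le1$,
\[
\varphi_\lambda(t)=\frac1{2\pi}\int_0^{2\pi}\big(e^{2t}\cos^2\theta+e^{-2t}\sin^2\theta\big)^{-(1-s)/2}\de\theta\ge e^{-(1-s)t}.
\]
Letting $j\to\infty$ in~\eqref{eq:correlation} shows that $\sigma_f$ gives no mass to $1-s<\alpha$, and in particular none to $\lambda<\alpha/4$. Such functions $f$ span a dense subspace of the rotation invariant functions of mean zero. So $-\LapFol$ has no spectrum in $(0,\alpha/4)$. This proves the theorem for large~$g$, and by~\cite{AGY06} we can enlarge $C$ to cover all $g\ge2$.
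\end{proof}

\begin{thebibliography}{ALMR24}

\bibitem[ACM19]{ACM19} J.~S. Athreya, Y.~Cheung, and H.~Masur, \emph{Siegel--Veech transforms are in $L^2$}, J. Mod. Dyn. 14 (2019).

\bibitem[ALMR24]{ALMR24} J.~S. Athreya, J.~Lagac\'e, M.~M\"oller, and M.~Raum, \emph{Spectral decomposition and Siegel--Veech transforms for strata: The case of marked tori}, arXiv preprint, April 2024.

\bibitem[AG13]{AG13} A.~Avila and S.~Gou\"ezel, \emph{Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow}, Ann. of Math. 178 (2013).

\bibitem[AGY06]{AGY06} A.~Avila, S.~Gou\"ezel, and J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006).

\bibitem[BE84]{BE84} I.~Berstein and A.~L. Edmonds, \emph{On the classification of generic branched coverings of surfaces}, Illinois J. Math. 28 (1984).

\bibitem[Buj14]{Buj14} G.~Bujokas, \emph{The Hurwitz space of covers of an elliptic curve $E$ and the Severi variety of curves in $E\times\mathbb P^1$}, arXiv:1409.0927.

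\bibitem[CJM10]{CJM10} R.~Cavalieri, P.~Johnson, and H.~Markwig, \emph{Tropical Hurwitz numbers}, J. Algebraic Combin. 32 (2010).

\bibitem[DJ02]{DJ02} J.~Dymara and T.~Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. 150 (2002).

\bibitem[EKZ14]{EKZ14} A.~Eskin, M.~Kontsevich, and A.~Zorich, \emph{Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow}, Publ. Math. IH\'ES 120 (2014).

\bibitem[For02]{For02} G.~Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).

\bibitem[GK87]{GK87} D.~Gabai and W.~H. Kazez, \emph{The classification of maps of surfaces}, Invent. Math. 90 (1987).

\bibitem[Gar73]{Gar73} H.~Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973).

\bibitem[Har83]{Har83} J.~Harer, \emph{The second homology group of the mapping class group of an orientable surface}, Invent. Math. 72 (1983).

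\bibitem[Kas11]{Kas11} M.~Kassabov, \emph{Subspace arrangements and property T}, Groups Geom. Dyn. 5 (2011).

\bibitem[LLO25]{LLO25} J.~Leake, K.~Lindberg, and S.~Oveis Gharan, \emph{Optimal trickle-down theorems for path complexes via $C$-Lorentzian polynomials with applications to sampling and log-concave sequences}, arXiv:2503.01005.

\bibitem[LSV99]{LSV99} C.~Liverani, B.~Saussol, and S.~Vaienti, \emph{A probabilistic approach to intermittency}, Ergodic Theory Dynam. Systems 19 (1999).

\bibitem[Mag19]{Mag19} M.~Magee, \emph{On Selberg's eigenvalue conjecture for moduli spaces of abelian differentials}, Compos. Math. 155 (2019).

\bibitem[MR19]{MR19} M.~Magee and R.~R\"uhr, \emph{Counting saddle connections in a homology class modulo~$q$}, with an appendix by R.~Guti\'errez-Romo, J. Mod. Dyn. 15 (2019).

\bibitem[NRW20]{NRW20} A.~Nevo, R.~R\"uhr, and B.~Weiss, \emph{Effective counting on translation surfaces}, Adv. Math. 360 (2020).

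\bibitem[Put26]{Put26} A.~Putman, \emph{The rational homology of quotients of the curve complex}, arXiv:2610.10775.

\bibitem[Rat87]{Rat87} M.~Ratner, \emph{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems 7 (1987).

\bibitem[Sel65]{Sel65} A.~Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. 8 (1965).

\bibitem[Vee82]{Vee82} W.~A. Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. 115 (1982).

\end{thebibliography}
\end{document}
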